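\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\der}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\tQ}{\widetilde{Q}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\title[Convex conductors attract]{An attraction theorem for the Casimir force between convex obstacles}
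\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sign of the Casimir force between compact obstacles in $\R^d$, $d\geq 2$, for the electromagnetic field and for scalar fields with Dirichlet or Neumann conditions. The electromagnetic force is known to be attractive between mirror images, and it can be repulsive for other shapes. We prove that perfect conductors which are convex, or merely star-shaped, always attract. If the $j$-th body is star-shaped about $c_j$, then the forces $F_j$ and the interaction energy $E$ satisfy $\sum_j F_j\cdot c_j\leq E<0$. This requires no symmetry, no smoothness and no restriction on the distances, and it excludes any equilibrium. We also treat dielectrics with arbitrary causal dispersion. For example, a ball of any such material is attracted by every star-shaped body of any such material. A smooth convex conductor that is repelled by a smooth torus shows that the hypothesis on the shape cannot be dropped. Along the way the relative trace formula is extended to rough compact obstacles.
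\end{abstract}

\maketitle

\section{Introduction}

Let $K_1,\dots,K_N$, $N\geq2$, be pairwise disjoint compact subsets of $\R^d$, $d\geq 2$, with union $K$. We regard them as rigid bodies in empty space. A quantum field that obeys boundary conditions on $K$ has a vacuum energy which depends on the positions of the bodies, and this gives rise to the Casimir force. For the scalar field with Dirichlet conditions on smooth bodies, Hanisch, Strohmaier and Waters \cite{HSW} proved that this energy is the trace of a trace-class operator and that
\begin{equation}\label{eq:HSW}
 E=\frac12\Tr\Bigl(\Delta_K^{\frac12}-\sum_{j=1}^N\Delta_{K_j}^{\frac12}+(N-1)\Delta^{\frac12}\Bigr)=\frac1{2\pi}\int_0^\infty\Xi(\rmi\kappa)\,d\kappa .
\end{equation}
Here $\Delta$ is the positive Laplacian, the subscript indicates where boundary conditions are imposed, and $\Xi=\log\det(Q\tQ^{-1})$ compares the single layer operator $Q$ with its block diagonal part $\tQ$. Fang and Strohmaier \cite{FS} identified $-\nabla E$ with the force obtained from the stress energy tensor. Formula \eqref{eq:HSW} was extended to Maxwell's equations on Lipschitz domains by Strohmaier and Waters \cite{SW}, and to Neumann and transmission conditions by Hofmann and Strohmaier \cite{HS}. These works justify determinant formulae from the physics literature, see \cite{EGJK,KK08}.

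The most basic qualitative question about the force is whether it is attractive. Kenneth and Nussinov \cite{KN} observed that $E$ is negative and conjectured that two conductors of any shape attract. Kenneth and Klich \cite{KK06} proved this for two bodies that are mirror images of each other, and Bachas \cite{Bachas} explained their theorem by reflection positivity. The general conjecture fails: Levin, McCauley, Rodriguez, Reid and Johnson \cite{LMRRJ} showed, by a symmetry argument for an idealised particle and by numerical computation, that a metallic needle can be repelled by a plate with a hole. Rahi, Kardar and Emig \cite{RKE} showed that Casimir forces between dielectrics in vacuum admit no \emph{stable} equilibrium, but this does not determine their direction. Apart from planar geometries, asymptotic regimes and explicitly computable examples, we know of no result that gives attraction for the electromagnetic field without mirror symmetry.

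In this paper we prove the conjecture of \cite{KN} for all convex conductors and, more generally, for any number of star-shaped ones.

\subsection{Setting}

A \emph{body} is a compact subset of $\R^d$ whose boundary has measure zero. A \emph{configuration} is a tuple $\bK=(K_1,\dots,K_N)$ of pairwise disjoint bodies. Fix $0\leq p\leq d-1$ and let $\calH$ be the space of real $p$-forms $u\in L^2(\R^d)$ with $\der u\in L^2(\R^d)$. For $\kappa>0$ we write $\calH_\kappa$ for this space with the inner product
$$
 \langle u,v\rangle_\kappa=\langle\der u,\der v\rangle_{L^2}+\kappa^2\langle u,v\rangle_{L^2}.
$$
For a compact set $K$ let $\calV_K$ be the closure in $\calH$ of the smooth forms with compact support in $\R^d\setminus K$. The quadratic form $\|\der u\|_{L^2}^2$ on $\calV_K$ defines a self-adjoint operator $L_K$ in $L^2(\R^d\setminus K)$. Functions of $L_K$ are extended by zero to $L^2(K)$. Three cases are of physical interest.
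\begin{itemize}
\item If $d=3$ and $p=1$, then $L_K=\curl\curl$ with the boundary condition of a perfect conductor. This is the electromagnetic field.
\item If $p=0$, then $L_K$ is the Dirichlet Laplacian.
\item If $p=d-1$, then $L_K$ is, apart from its kernel, unitarily equivalent to the Neumann Laplacian.
\end{itemize}
With $K=\bigcup_jK_j$, the relative operator is defined on $C_0^\infty(\R^d\setminus\partial K)$ by
$$
 D=L_K^{\frac12}-\sum_{j=1}^NL_{K_j}^{\frac12}+(N-1)L_\emptyset^{\frac12}.
$$

We define $\Xi$ in a way that also covers dielectrics. For a body $K$ let $P_K$ be the orthogonal projection in $\calH_\kappa$ onto $\calN_K=\calV_K^\perp$. For a number $\chi\in(0,\infty)$ define operators on $\calH_\kappa$ by
$$
 \langle Y_{K,\chi}u,v\rangle_\kappa=\kappa^2\chi\int_Ku\cdot v\,dx,\qquad A_{K,\chi}=Y_{K,\chi}(1+Y_{K,\chi})^{-1},\qquad A_{K,\infty}=P_K .
$$
Given a tuple $A=(A_1,\dots,A_N)$ of non-negative operators, let $T(A)$ be the operator on $\calH_\kappa^N$ with entries $A_j^{1/2}A_k^{1/2}$ for $j\neq k$ and zero for $j=k$. We set
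$$
 \Phi(A)=\log\det(1+T(A)),\qquad \Phi(\kappa;\bK,\chi_1,\dots,\chi_N)=\Phi(A_{K_1,\chi_1},\dots,A_{K_N,\chi_N}).
$$

\begin{definition}
A material is either the constant $\chi=\infty$, called a perfect conductor, or a continuous function $\chi:(0,\infty)\to(0,\infty)$ such that $\kappa^2\chi(\kappa)$ is non-decreasing.
\end{definition}

In electrodynamics $1+\chi(\kappa)$ is the permittivity at frequency $\rmi\kappa$. The Kramers--Kronig relation $\chi(\kappa)=\int(\omega^2+\kappa^2)^{-1}d\mu(\omega)$, with $\mu\geq0$, shows that the definition includes every local, isotropic, non-magnetic medium that is causal and passive. If $K_j$ consists of the material $\chi_j$, we put
\begin{equation}\label{eq:defE}
 \Xi_\bK(\rmi\kappa)=\Phi\bigl(\kappa;\bK,\chi_1(\kappa),\dots,\chi_N(\kappa)\bigr),\qquad E(\bK)=\frac1{2\pi}\int_0^\infty\Xi_\bK(\rmi\kappa)\,d\kappa .
\end{equation}

\subsection{Main results}

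We begin with a preparatory theorem. It shows that \eqref{eq:defE} makes sense and that \eqref{eq:HSW} needs no smoothness of the boundary.

\begin{theorem}\label{thm:trace}
For every configuration and all materials the function $\Xi_\bK(\rmi\kappa)$ is well defined, continuous and integrable on $(0,\infty)$. The energy $E(K_1+a_1,\dots,K_N+a_N)$ is smooth in $a$ near $a=0$. We have $E\leq0$, and $E<0$ if two of the bodies have positive volume. If all bodies are perfect conductors, then $D$ extends to a trace-class operator and $E=\frac12\Tr D$.
\end{theorem}

The force on $K_j$ is $F_j=-\nabla_{a_j}E|_{a=0}$. Translation invariance gives $\sum_jF_j=0$. Recall that $K_j$ is star-shaped about $c_j$ if it contains the segment from $c_j$ to each of its points. We move the bodies apart by rigid translations that take $c_j$ to $sc_j$, keeping the materials fixed:
$$
 K_j(s)=K_j+(s-1)c_j,\qquad \bK(s)=(K_1(s),\dots,K_N(s)),\qquad s\geq1 .
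$$
The following is our main result.

\begin{theorem}\label{thm:main}
Suppose that each $K_j$ is star-shaped about $c_j$ and is a perfect conductor or has constant $\chi_j$. Then the $K_j(s)$ are pairwise disjoint and $s\mapsto sE(\bK(s))$ is non-decreasing on $[1,\infty)$. Moreover,
\begin{equation}\label{eq:virial}
 \sum_{j=1}^NF_j\cdot c_j\leq E(\bK).
\end{equation}
In particular, if two of the bodies have positive volume, then $E(\bK(s))$ is strictly increasing and the forces cannot all vanish.
\end{theorem}

A convex body is star-shaped about each of its points. For two bodies \eqref{eq:virial} therefore gives the following.

\begin{corollary}\label{cor:convex}
Let $K_1,K_2$ be disjoint convex perfect conductors with non-empty interior, and let $F$ be the force on $K_2$. Then
$$
 F\cdot(x-y)\geq|E|>0\qquad\text{for all }x\in K_1,\ y\in K_2 .
$$
Thus $F$ is perpendicular to a plane that separates the bodies, and it points from $K_2$ towards this plane. Its component along a shortest segment from $K_2$ to $K_1$ is at least $|E|/\mathrm{dist}(K_1,K_2)$.
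\end{corollary}

A dispersive material has its own length scale, so the scale invariance behind Theorem \ref{thm:main} is lost. Attraction nevertheless persists in the following situations.

\begin{theorem}\label{thm:real}
Let $d=3$ and $p=1$. Suppose that each $K_j$ has positive volume, is star-shaped about $c_j$, and consists of an arbitrary material. Then $\sum_jF_j\cdot c_j<0$ and $E(\bK(s))$ is strictly increasing in each of the following cases.
\begin{enumerate}
\item $N=2$ and $K_1$ is a ball with centre $c_1$.
\item $K_1$ is convex and centrally symmetric about $c_1$. Every other body is a perfect conductor, or has constant $\chi_j$, or is a ball or a prolate spheroid with centre $c_j$.
\item $N=2$, both bodies are convex with centroids $c_j$, and both functions $\kappa\chi_j(\kappa)$ are non-decreasing.
\end{enumerate}
\end{theorem}

The last theorem shows that convexity of only one of two conductors is not enough. The geometry and the symmetry argument are those of \cite{LMRRJ}. What we add is a proof for smooth bodies of finite size.

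\begin{theorem}\label{thm:repel}
Let $d=3$ and $p=1$. There are a smooth solid torus $K_1$ and a smooth convex body $K_2$, both perfect conductors and invariant under rotations about the $x_3$-axis, such that $K_1$ lies below and $K_2$ above a horizontal plane and $F_2$ is a positive multiple of $e_3$.
\end{theorem}

The proof of Theorem \ref{thm:main} combines two facts. Shrinking a body raises the energy, and dilating the whole configuration by $s$ divides the energy by $s$. For star-shaped bodies the rigid motion from $\bK$ to $\bK(s)$ is a dilation followed by a shrinking. Each ingredient has a history. For the Dirichlet field, monotonicity under inclusion can be read off from the worldline representation of \cite{GLM}. In general it rests on the positivity of scattering operators at imaginary frequency, which is also used in \cite{KK06,RKE}. For $N=2$ it is the data processing inequality, since $-\frac12\Xi$ has the form of the Gaussian mutual information of \cite{GY}. Global dilations of conductors are considered in \cite{Nussinov}, and Lax and Phillips \cite{LP} combined domain monotonicity with dilations to study imaginary resonances of star-shaped obstacles. To our knowledge the consequence for Casimir forces has not been drawn before.

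Theorem \ref{thm:real} needs more, because a dilation makes a dispersive body more transparent. We bound this loss in Proposition \ref{prop:sub}, and we show in Section \ref{sec:dilate} how the growth of the body makes up for it.

\subsection{Applications in Physics}

We use units with $\hbar=c=1$. For Lipschitz conductors, $E$ is the Casimir energy of \cite{HSW,SW}, see Remark \ref{rem:layer}. For two dielectrics $\Xi=\log\det(1-A_1A_2)$ is the determinant of \cite{KK08}, and we follow the physics literature in taking \eqref{eq:defE} as the definition of the energy. Case (1) of Theorem \ref{thm:real} covers a spherical probe near a convex sample of any shape. Case (3) covers Ohmic conductors, $\chi=\sigma/\kappa$, and Debye dielectrics. The repulsion of anisotropic atoms by wedges and cylinders described in \cite{Milton} is consistent with Corollary \ref{cor:convex}, because it refers to the component of the force along a line that misses the conductor.

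All our results concern zero temperature. We do not know whether Corollary \ref{cor:convex} has an analogue at every positive temperature, or for two arbitrary convex bodies with arbitrary dispersion.

\section{Layer potentials on compact sets}\label{sec:layer}

Let $\der^*$ be the codifferential and $G_\kappa=(\Delta+\kappa^2)^{-1}$, acting componentwise. We write $G_\kappa(x-y)$ for its kernel and put $\ell(\kappa)=1+|\log\kappa|$. The letters $C,c$ denote positive constants that are independent of $\kappa$.

By truncation and mollification, every $u\in\calH$ that vanishes near $K$ lies in $\calV_K$. In particular test forms are dense in $\calH$, and the dual $\calH'$ is a space of distributions, which we call currents. The Riesz isomorphism $\calH'\to\calH_\kappa$ is
\begin{equation}\label{eq:S}
 \calS_\kappa=(\der^*\der+\kappa^2)^{-1}=(1+\kappa^{-2}\der\der^*)G_\kappa .
\end{equation}
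Hence the dual inner product is
$$
 q_\kappa(J,J')=\langle J,\calS_\kappa J'\rangle=\langle J,G_\kappa J'\rangle+\kappa^{-2}\langle\der^*J,G_\kappa\der^*J'\rangle .
$$
Let $\calE_\kappa$ denote the vector-valued space $H^{-1}(\R^d)$ with the inner product $\langle f,G_\kappa f'\rangle$. Then
$$
 J\mapsto\hat J=(J,\kappa^{-1}\der^*J)
$$
is an isometry of $(\calH',q_\kappa)$ into $\calE_\kappa$ that preserves supports.

The space $\calC_K$ of currents supported in $K$ is the annihilator of $\calV_K$, so $\calN_K=\calS_\kappa\calC_K$. We say that $u\in\calH$ is \emph{free} on an open set if $(\der^*\der+\kappa^2)u=0$ there. Thus $\calN_K$ consists of the forms that are free outside $K$. A free form satisfies $\der^*u=0$ and $(\Delta+\kappa^2)u=0$, and is therefore smooth.

Fix a configuration and write $P_j=P_{K_j}$. Let $U_b$ be translation by $b\in\R^d$, and let $T_a$ be the operator on $\calH_\kappa^N$ with entries $P_jU_{a_k-a_j}P_k$ for $j\neq k$ and zero diagonal. In particular $T_0=T(P_1,\dots,P_N)$.

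\begin{proposition}\label{prop:bounds}
For $a$ in a neighbourhood of zero, $T_a$ is a smooth family of trace-class operators, and for all $\kappa>0$
\begin{equation}\label{eq:bounds}
 \|\partial_a^\alpha T_a\|_1\leq C_\alpha\,\ell(\kappa)e^{-c\kappa},\qquad 1+T_a\geq c\,\ell(\kappa)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
The operator $T_a$ vanishes on the orthogonal complement of $\bigoplus_j\calN_{K_j}$. We use $\calS_\kappa$ to identify $\bigoplus_j\calN_{K_j}$ with $\bigoplus_j(\calC_{K_j},q_\kappa)$. Then $T_a$ is the operator of the form $\sum_{j\neq k}q_\kappa(U_{a_j}J_j,U_{a_k}J_k')$. Choose $\psi_j\in C_0^\infty(\R^d)$ with disjoint supports and $\psi_j=1$ near $K_j$. The $(j,k)$ term is the pairing of $\hat J_j\otimes\hat J_k'$ with the kernel
$$
 \psi_j(x)\,G_\kappa(x+a_j-y-a_k)\,\psi_k(y).
$$
Smoothness and the first bound thus follow from Lemma \ref{lem:kernel}.

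Let $J=\sum_jU_{a_j}J_j$. The quadratic form of $1+T_a$ at $(J_1,\dots,J_N)$ equals $q_\kappa(J,J)$. For small $a$ we have $U_{a_j}\hat J_j=\psi_j\hat J$, so Lemma \ref{lem:cutoff} gives $q_\kappa(J_j,J_j)\leq C\ell(\kappa)q_\kappa(J,J)$. Summing over $j$ proves the second bound.
\end{proof}

\begin{rem}\label{rem:layer}
The space $\calN_{K_j}$ is the orthogonal sum of $\calN_{\partial K_j}$ and the closure of the test forms supported in the interior of $K_j$. The second summand is orthogonal to $\calN_{K_k}$ for $k\neq j$. For perfect conductors, $\Xi$ is therefore unchanged if each $K_j$ is replaced by $\partial K_j$. For Lipschitz bodies this replacement turns $D$ into the operator of \cite{HSW} if $p=0$, and into the operator $C_E$ of \cite{SW} if $d=3$ and $p=1$. Up to a scalar factor, $q_\kappa$ restricted to $\calC_{\partial K}$ is then the form of the single layer operator or of the electric field operator. For $p=d-1$ it is the form of the hypersingular operator used in \cite{HS}.
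\end{rem}

Finally we record the variational description of $A=A_{K,\chi}$ for $\chi<\infty$. Completing the square gives
\begin{equation}\label{eq:var}
 \langle Au,u\rangle_\kappa=\min_{v\in\calH}\Bigl(\|u-v\|_\kappa^2+\kappa^2\chi\int_K|v|^2dx\Bigr).
\end{equation}
The minimiser is the \emph{total field} $v=(1+Y_{K,\chi})^{-1}u=u-Au$, and $Au=Y_{K,\chi}v$. If $u$ is free in the interior of $K$, then there we have
\begin{equation}\label{eq:inside}
 \der^*v=0,\qquad \bigl(\Delta+(1+\chi)\kappa^2\bigr)v=0 .
\end{equation}
Since $Y_{K,\chi}$ vanishes on $\calV_K$, we have $0\leq A_{K,\chi}\leq P_K$. Together with \eqref{eq:var} and the inclusion $\calN_{K'}\subset\calN_K$ this shows
\begin{equation}\label{eq:order}
 A_{K',\chi'}\leq A_{K,\chi}\qquad\text{if } K'\subset K\text{ and }\chi'\leq\chi\leq\infty .
\end{equation}

\section{The structure of $\Xi$ for several bodies}\label{sec:structure}

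Fix $\kappa>0$ and a configuration $\bK$. We call a tuple $A$ \emph{admissible} if $0\leq A_j\leq P_j$ for all $j$. In this case $A_j^{1/2}=P_jA_j^{1/2}$. Viewing $A$ as a block diagonal contraction, we obtain $T(A)=A^{1/2}T_0A^{1/2}$. Hence $T(A)$ inherits both bounds \eqref{eq:bounds}, and
\begin{equation}\label{eq:Phibound}
 |\Phi(A)|\leq C\ell(\kappa)^2e^{-c\kappa}.
\end{equation}
Let $A^{(j)}$ be the tuple obtained by omitting $A_j$. For a tuple of length one we have $\Phi=0$. The next lemma isolates the dependence of $\Phi$ on a single body.

\begin{lemma}\label{lem:schur}
Let $A$ be admissible. For each $j$ there is a contraction $W_j:\calH_\kappa^{N-1}\to\calH_\kappa$ that does not depend on $A_j$ and has range in $\sum_{k\neq j}\calN_{K_k}$, with the following properties. The operator $P_jW_j$ is trace-class, $M_j=W_j^*A_jW_j$ has norm less than one, and
\begin{equation}\label{eq:schur}
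 \Phi(A)=\Phi(A^{(j)})+\log\det(1-M_j).
\end{equation}
If $M_j=0$, then $A_jA_k=0$ for all $k\neq j$.
\end{lemma}

\begin{proof}
Take $j=1$. Put $T'=T(A^{(1)})$ and $S(u_2,\dots,u_N)=\sum_{k\geq2}A_k^{1/2}u_k$, so that
$$
 1+T(A)=\begin{pmatrix}1&A_1^{1/2}S\\ S^*A_1^{1/2}&1+T'\end{pmatrix}.
$$
We have $S^*S=T'+\mathrm{diag}(A_2,\dots,A_N)\leq1+T'$. Hence $W_1=S(1+T')^{-1/2}$ is a contraction. The operators $P_1P_k$ with $k\geq2$ are trace-class, and so is $P_1W_1$. The Schur complement of the upper left block is
$$
 1+T'-S^*A_1S=(1+T')^{\frac12}(1-M_1)(1+T')^{\frac12}.
$$
It is strictly positive because $1+T(A)$ is, and it has the same determinant as $1+T(A)$. Finally, $M_1=0$ implies $A_1^{1/2}S=0$.
\end{proof}

\begin{proposition}\label{prop:mono}
Let $A$ and $A'$ be admissible. Suppose that, for each $j$, we have $\langle A_j'u,u\rangle_\kappa\leq\langle A_ju,u\rangle_\kappa$ for all $u$ that are free near $K_j$. Then $\Phi(A)\leq\Phi(A')\leq0$.
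\end{proposition}

\begin{proof}
Replace $A_j$ by $A_j'$ for one index at a time. The forms in the range of $W_j$ are free near $K_j$, so each replacement decreases $M_j$. By the min-max principle it increases \eqref{eq:schur}. Comparing $A'$ with the zero tuple gives $\Phi(A')\leq0$.
\end{proof}

\begin{lemma}\label{lem:strict}
Let $A_j=A_{K_j,\chi_j}$ for all $j$. If $K_j$ and some other body $K_k$ have positive volume, then $M_j\neq0$ and $\Phi(A)<0$.
\end{lemma}

\begin{proof}
Elements of $\ker A_j$ vanish almost everywhere on $K_j$. Hence the closure of the range of $A_j$ contains $\calS_\kappa f$ for all $f\in L^2(K_j)$, and similarly for $A_k$. If $M_j=0$, these ranges are orthogonal, so the integral kernel of $\calS_\kappa$ vanishes almost everywhere on $K_j\times K_k$. The symbol of $\der\der^*$ is $|\xi|^2$ times a projection of rank $\binom{d-1}{p-1}$. By \eqref{eq:S}, the pointwise trace of the kernel of $\calS_\kappa$ at $x\neq y$ is therefore
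$$
 \Bigl(\tbinom dp-\tbinom{d-1}{p-1}\Bigr)G_\kappa(x-y)=\tbinom{d-1}pG_\kappa(x-y)>0 .
$$
Thus $M_j\neq0$, and \eqref{eq:schur} gives $\Phi(A)<\Phi(A^{(j)})\leq0$.
\end{proof}

Next we show that $|\Phi|$ grows at most linearly in each susceptibility.

\begin{proposition}\label{prop:sub}
Let $A$ be admissible with $A_j=A_{K_j,\chi_j}$ and $\chi_j<\infty$. For $t\geq1$ let $A^t$ be obtained from $A$ by replacing $\chi_j$ by $t\chi_j$. Then
$$
 \Phi(A^t)\geq t\,\Phi(A)+\tfrac12(t-1)\|M_j\|^2 .
$$
\end{proposition}

\begin{proof}
Write $Y=Y_{K_j,\chi_j}$, $W=W_j$, $B(t)=tY(1+tY)^{-1}$ and $M(t)=W^*B(t)W$. Since $B=P_jBP_j$, the family $M(t)$ is smooth in trace norm. We have $t\dot B=B-B^2$, and $M^2\leq W^*B^2W$ because $WW^*\leq1$. Hence $0\leq t\dot M\leq M-M^2$. The function $I(t)=-\log\det(1-M(t))$ therefore satisfies
$$
 t\dot I=\Tr\bigl((1-M)^{-1}t\dot M\bigr)\leq\Tr M\leq I-\tfrac12\|M(t)\|^2\leq I-\tfrac12\|M_j\|^2 .
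$$
Integrating the resulting bound for the derivative of $I/t$ gives $I(t)\leq tI(1)-\frac12(t-1)\|M_j\|^2$. The claim follows from \eqref{eq:schur} and $\Phi(A^{(j)})\leq0$.
\end{proof}

\begin{lemma}\label{lem:scale}
For $s>0$ and $\chi_j\in(0,\infty]$ we have $\Phi(\kappa;s\bK,\chi_1,\dots,\chi_N)=\Phi(s\kappa;\bK,\chi_1,\dots,\chi_N)$.
\end{lemma}

\begin{proof}
The map $u\mapsto s^{1-d/2}u(\cdot/s)$, applied to the components of $u$, is unitary from $\calH_{s\kappa}$ to $\calH_\kappa$. It takes $\calV_{K_j}$ to $\calV_{sK_j}$, and it takes the form $(s\kappa)^2\int_{K_j}|u|^2$ to the form $\kappa^2\int_{sK_j}|u|^2$. Hence it intertwines $A_{K_j,\chi_j}$ and $A_{sK_j,\chi_j}$.
\end{proof}

\section{The relative trace}\label{sec:relative}

Give $\calC=\bigoplus_j\calC_{K_j}$ the inner product $\sum_jq_1(J_j,J_j')$, which does not depend on $\kappa$. Let $Q_\kappa$ and $\tQ_\kappa$ be the operators on $\calC$ of the forms $q_\kappa(\sum_jJ_j,\sum_jJ_j')$ and $\sum_jq_\kappa(J_j,J_j')$. They depend smoothly on $\kappa$. By Proposition \ref{prop:bounds} and its proof they are positive and invertible, and $Q_\kappa-\tQ_\kappa$ is smooth in trace norm. The restriction of $1+T_0$ to $\bigoplus_j\calN_{K_j}$ is unitarily equivalent to $\tQ_\kappa^{-1/2}Q_\kappa\tQ_\kappa^{-1/2}$. Conjugation with $\calS_\kappa$ gives
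\begin{equation}\label{eq:XiQ}
 \Xi_\bK(\rmi\kappa)=\log\det\bigl(1+\hat A_\kappa\tQ_\kappa^{-1}(Q_\kappa-\tQ_\kappa)\bigr),\qquad \hat A_\kappa=\bigoplus_j\calS_\kappa^{-1}A_{K_j,\chi_j(\kappa)}\calS_\kappa\big|_{\calC_{K_j}} .
\end{equation}
A block of $\hat A_\kappa$ is the identity for a perfect conductor. For any other material it is norm continuous in $\kappa$, since $Y_{K,\chi}=\kappa^2\chi\calS_\kappa1_K$.

\begin{theorem}\label{thm:rel}
If all bodies are perfect conductors, then $D$ extends to a trace-class operator and $\Tr D=\frac1\pi\int_0^\infty\Xi_\bK(\rmi\kappa)\,d\kappa$.
\end{theorem}

\begin{proof}
The computation of the trace follows \cite[Section 4]{HSW}. Put $R_K=(L_K+\kappa^2)^{-1}$ and
$$
 R_\rel=R_K-\sum_jR_{K_j}+(N-1)R_\emptyset .
$$
By the definition of $L_K$ we have $R_K=(1-P_K)\calS_\kappa$ on $L^2(\R^d)$. Define $Z:\calC\to L^2(\R^d)$ by $Z(J_1,\dots,J_N)=\calS_\kappa\sum_jJ_j$. Multiplication by cut-off functions shows $\calC_K=\sum_jC_j$ with $C_j=\calC_{K_j}$, so the range of $Z$ is $\calN_K$. The orthogonality relations that characterise $P_K$ and $P_j$ then give $P_K\calS_\kappa=ZQ^{-1}Z^*$ and $\sum_jP_j\calS_\kappa=Z\tQ^{-1}Z^*$. Therefore
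$$
 R_\rel=Z(\tQ^{-1}-Q^{-1})Z^* .
$$
This family is continuous in trace norm. Since $\|u\|_{L^2}\leq\kappa^{-1}\|u\|_\kappa$, we have $\|Z\tQ^{-1/2}\|\leq\sqrt N\kappa^{-1}$, and so
\begin{equation}\label{eq:Rrel}
 \kappa^2\|R_\rel\|_1\leq N\|T_0(1+T_0)^{-1}\|_1\leq C\ell(\kappa)^2e^{-c\kappa}.
\end{equation}

Let a dot denote the derivative in $\kappa$. From $\dot\calS_\kappa=-2\kappa\calS_\kappa^2$ we get $\dot Q=-2\kappa Z^*Z$. The trace-class operator $(\dot Q-\partial_\kappa\tQ)\tQ^{-1}$ has zero diagonal blocks and hence zero trace. Thus
$$
 \partial_\kappa\Xi_\bK(\rmi\kappa)=\Tr\bigl(\dot QQ^{-1}-(\partial_\kappa\tQ)\tQ^{-1}\bigr)=\Tr\bigl(\dot Q(Q^{-1}-\tQ^{-1})\bigr)=2\kappa\Tr R_\rel .
$$

For $u\in C_0^\infty(\R^d\setminus\partial K)$ the spectral theorem gives $L_K^{1/2}u=\frac2\pi\int_0^\infty(1-1_K-\kappa^2R_K)u\,d\kappa$. The same holds with $K_j$ or $\emptyset$ in place of $K$. In the combination $D$ the multiplication operators cancel, which leaves
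$$
 Du=-\frac2\pi\int_0^\infty\kappa^2R_\rel\,u\,d\kappa .
$$
By \eqref{eq:Rrel} the integral of $\kappa^2R_\rel$ converges in trace norm. Hence $\Tr D=-\frac1\pi\int_0^\infty\kappa\,\partial_\kappa\Xi_\bK(\rmi\kappa)\,d\kappa$. We integrate by parts, and the boundary terms vanish by \eqref{eq:Phibound}.
\end{proof}

\section{Dilating a single body}\label{sec:dilate}

In this section we improve \eqref{eq:order} for homothetic bodies. If $K$ is star-shaped about $c$ and $0<t<1$, we write $K^t=c+t(K-c)\subset K$.

\begin{definition}
The body $K$ has index $\beta\geq0$ about $c$ if $\int_{K^t}f\leq t^\beta\int_Kf$ for all $0<t<1$ and all non-negative $f\in L^1(K)$ that are smooth and subharmonic in the interior of $K$.
\end{definition}

This property is invariant under similarities, and every star-shaped body has index $0$.

\begin{proposition}\label{prop:index}
Suppose that $K$ has index $\beta$ about $c$, that $\chi<\infty$, and that $u$ is free near $K$. Then $\langle A_{K^t,\chi}u,u\rangle_\kappa\leq\langle A_{K,t^\beta\chi}u,u\rangle_\kappa$.
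\end{proposition}

\begin{proof}
Let $v$ be the total field for $(K,t^\beta\chi)$. By \eqref{eq:inside}, $|v|^2$ is smooth and subharmonic in the interior of $K$. Hence $\chi\int_{K^t}|v|^2\leq t^\beta\chi\int_K|v|^2$. Now use $v$ as a trial form in \eqref{eq:var} for $(K^t,\chi)$.
\end{proof}

The next proof uses the torsion function in the same way as the known proofs of Hermite--Hadamard inequalities for subharmonic functions, see \cite{NP}.

\begin{lemma}\label{lem:index}
\begin{enumerate}
\item A convex body with interior point $c$ and $c-K\subset\rho(K-c)$ has index $2/(1+\rho)$ about $c$.
\item An ellipsoid with semi-axes $r_1\leq\dots\leq r_d$ has index $\sum_ir_1^2/r_i^2$ about its centre.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c=0$. In case (1) we can exhaust $K$ by smooth convex bodies whose constants tend to $\rho$, so we may assume that $K$ is smooth. Let $\nu$ be the outer normal, and let $\tau\geq0$ solve $\Delta\tau=1$ in $K$ with $\tau|_{\partial K}=0$. We claim that the stated value of $\beta$ satisfies
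\begin{equation}\label{eq:torsion}
 \beta|\nabla\tau|\leq x\cdot\nu\qquad\text{on }\partial K .
\end{equation}
In case (1) fix $x_0\in\partial K$ with normal $\nu_0$ and put $h=x_0\cdot\nu_0$. On $K$ we have $-\rho h\leq x\cdot\nu_0\leq h$. The maximum principle gives $\tau\leq\frac12(h-x\cdot\nu_0)(x\cdot\nu_0+\rho h)$, and hence $|\nabla\tau(x_0)|\leq\frac12(1+\rho)h$. In case (2) put $\sigma=\sum_ir_i^{-2}$ and $n(x)=(x_i/r_i^2)_i$. Then $\tau=(1-\sum_ix_i^2/r_i^2)/(2\sigma)$. On the boundary $|\nabla\tau|=|n|/\sigma$, $x\cdot\nu=1/|n|$ and $|n|\leq1/r_1$. This proves \eqref{eq:torsion}.

If $f\geq0$ is smooth and subharmonic near $K$, then Green's formula gives
$$
 \beta\int_Kf=\beta\int_K\tau\Delta f+\beta\int_{\partial K}|\nabla\tau|f\leq\int_{\partial K}(x\cdot\nu)f .
$$
By scaling the same holds for $tK$. For $f$ as in the definition, $m(t)=\int_{tK}f$ therefore satisfies $tm'\geq\beta m$ on $(0,1)$. So $t^{-\beta}m(t)$ is non-decreasing.
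\end{proof}

For balls we need an estimate of a different form, with a factor in front of the operator.

\begin{proposition}\label{prop:ball}
Let $d=3$, $p=1$, $s>1$ and $\chi\in(0,\infty]$, and let $B$ be a closed ball centred at the origin. If $u$ is free near $sB$, then
$$
 \langle A_{B,\chi}u,u\rangle_\kappa\leq s^{-1}\langle A_{sB,\,\chi/s^2}u,u\rangle_\kappa .
$$
\end{proposition}

\begin{proof}
A form $w\in\calH$ that vanishes on $B$ is the limit of $w(\cdot/t)$ as $t\downarrow1$, so it lies in $\calV_B$. Hence $\ker Y_{B,\chi}=\calV_B$, and $A_{B,\chi}\to P_B$ strongly as $\chi\to\infty$. We may therefore assume $\chi<\infty$.

Write $A=A_{B,\chi}$ and $w_s(x)=w(sx)$. For every $w\in\calH$ a change of variables gives
$$
 \|u-w\|_\kappa^2+\frac{\kappa^2\chi}{s^2}\int_{sB}|w|^2=s\Bigl(\|u_s-w_s\|_{s\kappa}^2+\kappa^2\chi\int_B|w_s|^2\Bigr).
$$
Since $\|\cdot\|_{s\kappa}\geq\|\cdot\|_\kappa$, formula \eqref{eq:var} and the positivity of $A$ yield
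$$
 s^{-1}\langle A_{sB,\chi/s^2}u,u\rangle_\kappa\geq\langle Au_s,u_s\rangle_\kappa\geq\langle Au,u\rangle_\kappa+2\langle Au,u_s-u\rangle_\kappa .
$$
Let $v$ be the total field for $(B,\chi)$. As $Au=Y_{B,\chi}v$, it suffices to show that
\begin{equation}\label{eq:cross}
 \int_Bv\cdot(u_s-u)\,dx\geq0 .
\end{equation}
Both quadratic forms in the proposition are invariant under $O(3)$, and the projections onto the isotypic components of $\calH_\kappa$ preserve the hypothesis on $u$. So we may assume that $u$ lies in one isotypic component.

Let $\mathcal M$ be the space of free vector fields of this isotypic type on an open ball about the origin. Each $w\in\mathcal M$ is a finite sum
\begin{equation}\label{eq:bessel}
 w(r\omega)=\sum_mi_m(\kappa r)H_m(\omega),
\end{equation}
where $H_m$ is an $\R^3$-valued spherical harmonic of degree $m$ and $i_m$ is the modified spherical Bessel function. Thus $w$ extends to a free field on $\R^3$, and $\mathcal M$ does not depend on the ball.

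We recall why $\mathcal M$ is zero or irreducible. The functions $x\cdot w$ and $x\cdot\curl w$ are annihilated by $\Delta+\kappa^2$. If both vanish, then on each sphere about the origin $w$ is tangential with zero surface divergence and zero surface curl, so $w=0$. The first function transforms as a scalar and the second as a pseudoscalar. In the direct sum of the scalar and the pseudoscalar solutions each irreducible representation of $O(3)$ occurs once, which proves the assertion.

Put $n=\sqrt{1+\chi}$. The restriction of $v=u-Au$ to $B$ depends only on $u|_B$, and $v(\cdot/n)\in\mathcal M$ by \eqref{eq:inside}. We obtain an equivariant linear map $\mathcal M\to\mathcal M$. Real irreducible representations of $O(3)$ are absolutely irreducible, so this map is multiplication by some $\mu\in\R$. Hence $v(x)=\mu w(nx)$ on $B$, where $w\in\mathcal M$ agrees with $u$ on $sB$. If $w=0$ there is nothing to prove. Otherwise let $R$ be the radius of $B$. By \eqref{eq:bessel},
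$$
 g(t)=\int_Bw(nx)\cdot w(tx)\,dx=\sum_m\|H_m\|_{L^2(\mathbb S^2)}^2\int_0^Ri_m(n\kappa r)\,i_m(t\kappa r)\,r^2dr .
$$
The functions $i_m$ are positive and increasing on $(0,\infty)$, and so is $g$. From $0\leq\langle Au,u\rangle_\kappa=\kappa^2\chi\mu g(1)$ we get $\mu\geq0$. The integral in \eqref{eq:cross} equals $\mu(g(s)-g(1))\geq0$.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Continuity follows from \eqref{eq:XiQ}, integrability from \eqref{eq:Phibound}, and the sign from Proposition \ref{prop:mono} and Lemma \ref{lem:strict}. For the translated bodies, conjugate the $j$-th copy of $\calH_\kappa$ by $U_{a_j}$. This gives $\Xi=\log\det(1+A^{1/2}T_aA^{1/2})$ with $A$ independent of $a$. By Proposition \ref{prop:bounds}, each $a$-derivative of this function is bounded by a constant times a power of $\ell(\kappa)$ times $e^{-c\kappa}$. Hence $E$ is smooth in $a$. The last statement is Theorem \ref{thm:rel}.
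\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $x\in K_j$ and $s\geq1$ we have
$$
 x+(s-1)c_j=s\bigl(c_j+s^{-1}(x-c_j)\bigr)\in sK_j .
$$
Thus $K_j(s)\subset sK_j$, and the $K_j(s)$ are disjoint. Apply Proposition \ref{prop:mono} to the configuration $s\bK$, using \eqref{eq:order}, and then Lemma \ref{lem:scale}. As the $\chi_j$ are constant, this gives
$$
 \Xi_{\bK(s)}(\rmi\kappa)\geq\Xi_{s\bK}(\rmi\kappa)=\Xi_\bK(\rmi s\kappa).
$$
Integration yields $sE(\bK(s))\geq E(\bK)$. For $s'\geq s$ we apply this to $\bK(s)$, with centres $sc_j$ and factor $s'/s$, and obtain $s'E(\bK(s'))\geq sE(\bK(s))$. The derivative of $sE(\bK(s))$ at $s=1$ is $E-\sum_jF_j\cdot c_j$, which proves \eqref{eq:virial}. The last assertion follows from $E<0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
Take $c_1=x$ and $c_2=y$ in \eqref{eq:virial} and use $F_1=-F_2$.
\end{proof}

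\begin{proof}[Proof of Theorem \ref{thm:real}]
In each case we find $\gamma\leq1$ such that
\begin{equation}\label{eq:gamma}
 h_s(\kappa):=\Xi_{\bK(s)}(\rmi\kappa/s)-s^\gamma\,\Xi_\bK(\rmi\kappa)\geq0\qquad(s>1,\ \kappa>0),
\end{equation}
and such that $\liminf_{s\downarrow1}h_s(\kappa)/(s-1)>0$ for every $\kappa$ if $\gamma=1$. This suffices. Indeed,
$$
 \frac1{2\pi}\int_0^\infty\frac{h_s(\kappa)}{s-1}\,d\kappa=\frac{sE(\bK(s))-s^\gamma E(\bK)}{s-1}\longrightarrow(1-\gamma)E-\sum_jF_j\cdot c_j\qquad(s\downarrow1).
$$
If $\gamma<1$, then $\sum_jF_j\cdot c_j\leq(1-\gamma)E<0$. If $\gamma=1$, the limit is positive by Fatou's lemma. The same reasoning applies to $\bK(s)$ with centres $sc_j$, so $E(\bK(s))$ has positive derivative for all $s\geq1$.

\emph{Cases (2) and (3).} For a perfect conductor put $\theta_j=0$. For any other body choose $\beta_j$ and $\eta_j$ such that $K_j$ has index $\beta_j$ about $c_j$ and $\kappa^{\eta_j}\chi_j(\kappa)$ is non-decreasing, and put $\theta_j=\max(\eta_j-\beta_j,0)$. Let $\gamma=\sum_j\theta_j$. We can always take $\eta_j=2$, and $\eta_j=0$ if $\chi_j$ is constant. By Lemma \ref{lem:index}, a centrally symmetric convex body has index $1$, while balls and prolate spheroids have index $2$. A convex body in $\R^3$ with centroid $c$ satisfies $c-K\subset3(K-c)$, see \cite{BF}, and so has index $\frac12$. In case (3) we take $\eta_j=1$. Hence $\gamma\leq1$ in both cases.

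The body $K_j(s)$ is the image of $sK_j$ under the homothety with centre $sc_j$ and ratio $1/s$. Moreover $s^{-\beta_j}\chi_j(\kappa/s)\leq s^{\theta_j}\chi_j(\kappa)$. Propositions \ref{prop:mono} and \ref{prop:index}, \eqref{eq:order} and Lemma \ref{lem:scale} therefore give
$$
 \Xi_{\bK(s)}(\rmi\kappa/s)\geq\Phi\bigl(\kappa/s;s\bK,(s^{\theta_j}\chi_j(\kappa))_j\bigr)=\Phi\bigl(\kappa;\bK,(s^{\theta_j}\chi_j(\kappa))_j\bigr).
$$
If all $\theta_j$ vanish, this is \eqref{eq:gamma}. Otherwise we apply Proposition \ref{prop:sub} successively to the bodies with positive exponent, beginning with $K_j$, say. This yields
$$
 h_s(\kappa)\geq\tfrac12(s^{\theta_j}-1)\|M_j\|^2 .
$$
Here $M_j$ belongs to the original configuration at frequency $\kappa$, and it is non-zero by Lemma \ref{lem:strict}.

\emph{Case (1).} For $N=2$, formula \eqref{eq:schur} and the concavity of the logarithm show that $\Phi(s^{-1}A_1,A_2)\geq s^{-1}\Phi(A_1,A_2)$. We apply Proposition \ref{prop:mono}, using Proposition \ref{prop:ball} for the first body and \eqref{eq:order} for the second. Since $\chi_j(\kappa/s)\leq s^2\chi_j(\kappa)$, we obtain
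\begin{align*}
 \Xi_{\bK(s)}(\rmi\kappa/s)&\geq s^{-1}\Phi\bigl(\kappa/s;s\bK,s^{-2}\chi_1(\kappa/s),\chi_2(\kappa/s)\bigr)\\
 &\geq s^{-1}\Phi\bigl(\kappa;\bK,\chi_1(\kappa),s^2\chi_2(\kappa)\bigr).
\end{align*}
If $\chi_2=\infty$, this is \eqref{eq:gamma} with $\gamma=-1$. Otherwise Proposition \ref{prop:sub} gives \eqref{eq:gamma} with $\gamma=1$ and $h_s(\kappa)\geq\frac1{2s}(s^2-1)\|M_2\|^2$, where again $M_2\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:repel}]
Write $x=(x',x_3)$. We first consider a flat annulus and a thin cylinder,
$$
 K_1=\{x_3=0,\ 1\leq|x'|\leq2\},\qquad K_2=\Gamma_\epsilon+ze_3,\qquad\Gamma_\epsilon=\{|x'|\leq\epsilon^2,\ |x_3|\leq\epsilon\}.
$$
Let $e(z)$ be their energy. We have $\Xi=\log\det(1-M)$ with $M=P_1P_2P_1$, and hence
\begin{equation}\label{eq:twosided}
 \|M\|\leq|\Xi|\leq(1-\|M\|)^{-1}\Tr M .
\end{equation}
In the first two steps $\epsilon$ is small and the constants do not depend on it.

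\emph{Step 1: $|e(1)|\geq c\,\epsilon^3/|\log\epsilon|$.} Let $z=1$ and $1\leq\kappa\leq2$. Put $r=|x'|$, and let $J_1=f_0(r)\delta(x_3)\,\der r\in\calC_{K_1}$ with $0\leq f_0\in C_0^\infty((1,2))$ and $f_0\neq0$. By \eqref{eq:S}, the third component of $\calS_\kappa J_1$ at the point $(0,x_3)$ is
$$
 2\pi\kappa^{-2}\int f_0(r)\,\partial_r\partial_{x_3}G_\kappa(r,0,x_3)\,r\,dr .
$$
This is positive for $x_3>0$, as one sees from \eqref{eq:heat}. So the third component is at least $c$ near $e_3$. Let
$$
 J_2=\epsilon^{-4}f\bigl(\epsilon^{-2}x',\epsilon^{-1}(x_3-1)\bigr)\,\der x_3\in\calC_{K_2},
$$
where $f\geq0$ is a fixed non-zero test function supported in $\Gamma_1$. Then $q_\kappa(J_1,J_2)\geq c\epsilon$ and $|\hat J_2|\leq C\epsilon^{-5}$. Integration over horizontal slices gives, for $x\in\Gamma_\epsilon$,
$$
 \int_{\Gamma_\epsilon}\frac{dy}{|x-y|}\leq C\int_0^{2\epsilon}\min(\epsilon^2,\epsilon^4/t)\,dt\leq C\epsilon^4|\log\epsilon| .
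$$
The cylinder has volume $2\pi\epsilon^5$, so $q_\kappa(J_2,J_2)\leq C\epsilon^{-1}|\log\epsilon|$. Therefore
$$
 \|M\|=\|P_1P_2\|^2\geq\frac{q_\kappa(J_1,J_2)^2}{q_\kappa(J_1,J_1)\,q_\kappa(J_2,J_2)}\geq\frac{c\,\epsilon^3}{|\log\epsilon|}.
$$
We integrate \eqref{eq:twosided} over $1\leq\kappa\leq2$ and use $\Xi\leq0$ elsewhere.

\emph{Step 2: $|e(2\epsilon)|\leq C\epsilon^5$.} Let $z=2\epsilon$, and let $\Omega\supset K_2$ be the closed ball of radius $\frac12$ about the origin. Denote by $\sigma$ the reflection in the plane $x_3=0$. If $w$ is a test form with $\sigma^*w=-w$, then $\der x_3\wedge w=O(|x_3|)$. Hence, for $\zeta\in C_0^\infty(\R)$ equal to one near zero, $\zeta(nx_3)w\to0$ in $\calH$ as $n\to\infty$. This shows that all odd forms lie in $\calV_{K_1}$. So every $u\in\calN_{K_1}$ satisfies $\sigma^*u=u$, and in particular $u_3(0)=0$.

For such $u$ define on $\Omega$
$$
 \phi_1(x)=\int_0^{x_3}u_3(0,t)\,dt,\qquad\phi_2(x)=\int_0^1(x',0)\cdot u(tx',x_3)\,dt,\qquad w=u-\der\phi_1-\der\phi_2 .
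$$
Then $\der w=\der u$. The homotopy formula for the maps $x\mapsto(tx',x_3)$ gives $|w(x)|\leq C|x'|\,\|\der u\|_{C^0(\Omega)}$. Choose cut-off functions $0\leq\psi_1,\psi_2\leq1$ that equal one near $K_2$, are supported in $\{|x|\leq5\epsilon\}$ and $\{|x'|\leq2\epsilon^2,\ |x_3|\leq4\epsilon\}$ respectively, and satisfy $|\der\psi_1|\leq C\epsilon^{-1}$ and $|\der\psi_2|\leq C\epsilon^{-2}$. Set
$$
 v=\der(\psi_1\phi_1)+\der(\psi_2\phi_2)+\psi_2w .
$$
Since $u_3(0)=0$, the first term is bounded by $C\epsilon\|u\|_{C^1(\Omega)}$, and its support has volume $O(\epsilon^3)$. The other two terms are bounded by $C\|u\|_{C^1(\Omega)}$, and $\der v=\der\psi_2\wedge w+\psi_2\,\der u$ is bounded by $C\|\der u\|_{C^0(\Omega)}$. These three forms are supported in a set of volume $O(\epsilon^5)$. As $v=u$ near $K_2$, we have $P_2u=P_2v$, and so
\begin{equation}\label{eq:small}
 \|P_2u\|_\kappa^2\leq\|v\|_\kappa^2\leq C\epsilon^5\bigl(\kappa^2\|u\|_{C^1(\Omega)}^2+\|\der u\|_{C^0(\Omega)}^2\bigr).
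\end{equation}

Write $u=\calS_\kappa J$ with $J\in\calC_{K_1}$. Then $\kappa u=\kappa G_\kappa J+\der G_\kappa(\kappa^{-1}\der^*J)$ and $\der u=\der G_\kappa J$. Let $\psi,\psi'$ be cut-off functions with disjoint supports that equal one near $K_1$ and $\Omega$ respectively. By Sobolev embedding, the bracket in \eqref{eq:small} is at most $C(1+\kappa)^2\|\psi'G_\kappa\psi\hat J\|_{H^4}^2$. We sum \eqref{eq:small} over an orthonormal basis of $\calN_{K_1}$. The corresponding $\hat J$ are orthonormal in $\calE_\kappa$, so Lemma \ref{lem:kernel} gives
$$
 \Tr M\leq C\epsilon^5\ell(\kappa)^2e^{-c\kappa}.
$$
Proposition \ref{prop:bounds}, applied to the pair $(K_1,\Omega)$, gives $1-\|M\|\geq1-\|P_1P_\Omega\|\geq c/\ell(\kappa)$. The claim now follows from \eqref{eq:twosided}.

\emph{Step 3.} Fix $\epsilon$ so small that $e(1)<e(2\epsilon)$. Choose smooth solid tori that decrease to $K_1$, and smooth convex bodies that decrease to $\Gamma_\epsilon$. We take all of them rotationally symmetric and within distance $\epsilon/3$ of their limits. For $z\geq2\epsilon$ the resulting bodies $K_1^n$ and $K_2^n$ are separated by the plane $x_3=\epsilon/2$. The spaces $\calN_{K_j^n}$ decrease to $\calN_{K_j}$, so the projections $P_j^n$ converge strongly to $P_j$. Hence $P_1^nP_2^n=P_1^n(P_1^1P_2^1)P_2^n$ converges to $P_1P_2$ in trace norm. By Proposition \ref{prop:mono} and dominated convergence, the energies $e_n(z)$ converge to $e(z)$. Thus $e_n(1)<e_n(2\epsilon)$ for some $n$, and $e_n'(z)<0$ for some $z\in(2\epsilon,1)$. At this height $F_2\cdot e_3>0$, and $F_2$ is parallel to $e_3$ by rotational symmetry.
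\end{proof}

\appendix

\section{Estimates for the free resolvent}

We use the heat kernel representation
\begin{equation}\label{eq:heat}
 G_\kappa(x)=\int_0^\infty(4\pi t)^{-\frac d2}e^{-\kappa^2t-\frac{|x|^2}{4t}}\,dt .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $\psi,\psi'\in C_0^\infty(\R^d)$ have disjoint supports and let $m\geq1$. For $b\in\R^d$ near zero, the kernel $\psi'(x)G_\kappa(x-y+b)\psi(y)$ defines a trace-class operator $H^{-1}(\R^d)\to H^m(\R^d)$ that is smooth in $(\kappa,b)$. Its derivatives $\partial_b^\alpha$ have trace norm at most $C_\alpha\ell(\kappa)e^{-c\kappa}$. The same bounds hold for the operator viewed as a map from $\calE_\kappa$ to $H^m(\R^d)$ or to the dual of $\calE_\kappa$.
\end{lemma}

\begin{proof}
Let $0<r_0\leq|x|\leq r_1$. Since $d\geq2$, every $x$-derivative of the heat kernel is bounded there by $C(1+t)^{-1}e^{-r_0^2/(8t)}$. Using $\frac12\kappa^2t+\frac{r_0^2}{8t}\geq\frac12r_0\kappa$ in \eqref{eq:heat}, we find
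$$
 |\partial^\alpha G_\kappa(x)|\leq C_\alpha e^{-r_0\kappa/2}\int_0^\infty\frac{e^{-\kappa^2t/2}}{1+t}\,dt\leq C_\alpha'\,\ell(\kappa)e^{-r_0\kappa/2}.
$$
A smooth kernel supported in a fixed compact set can be expanded in a Fourier series on a larger cube and then multiplied by fixed cut-off functions in $x$ and $y$. This writes the operator as a sum of rank one operators and bounds its trace norm by finitely many derivatives of the kernel. For the last statement we use $\|f\|_{H^{-1}}\leq(1+\kappa)\|f\|_{\calE_\kappa}$ and the dual inequality, and decrease $c$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Multiplication by $\psi\in C_0^\infty(\R^d)$ has norm at most $C\ell(\kappa)^{1/2}$ on $\calE_\kappa$.
\end{lemma}

\begin{proof}
By duality it is enough to consider scalar functions with the norm $\|u\|_\kappa^2=\|\nabla u\|_{L^2}^2+\kappa^2\|u\|_{L^2}^2$. We have $\|\psi u\|_\kappa\leq\|\psi\|_\infty\|u\|_\kappa+\|u\nabla\psi\|_{L^2}$. Split $u=u_0+u_1$ into the parts with frequencies $|\xi|\leq1$ and $|\xi|>1$. Then $\|u_1\|_{L^2}\leq\|u\|_\kappa$, and the Cauchy--Schwarz inequality gives
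$$
 \|u_0\|_\infty^2\leq C\|u\|_\kappa^2\int_{|\xi|\leq1}\frac{d\xi}{|\xi|^2+\kappa^2}\leq C\ell(\kappa)\|u\|_\kappa^2 .
$$
Since $\nabla\psi$ is bounded and has compact support, the claim follows.
\end{proof}

\end{document}
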